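\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Square discriminants of random polynomials]
{Square discriminants of random polynomials with bounded coefficients}
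\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial of degree $n$ whose coefficients are drawn independently from a fixed finite set of integers, with nonzero leading and constant terms.
We prove that, with probability $1-O((\log n)^{16}/n)$, some prime divides the discriminant of $f$ exactly once.
This rules out the alternating group as the Galois group of $f$, unconditionally and with a power saving, for every non-degenerate coefficient law.
Under the Riemann hypothesis for Dedekind zeta functions, we deduce that a random $0,1$ polynomial fails to have Galois group $S_n$ with probability asymptotic to $\sqrt{2/(\pi n)}$.
The proof combines a sieve over exponentially large primes with a bound for tangencies obtained by the polynomial method.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Galois group of a separable polynomial $f\in\ZZ[x]$ of degree $n$ is a subgroup of the symmetric group $S_n$.
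It lies in the alternating group $A_n$ exactly when the discriminant $\Delta(f)$ is a square.
A random polynomial is expected to have Galois group $S_n$, and reducibility is expected to be the main source of exceptions.
The group $A_n$ is the hardest one to exclude, since it is $(n-2)$-transitive and cannot be recognised from its action on a few roots.
There are two standard models of a random polynomial, and we describe what is known in each.

In the first model, the degree is fixed and the coefficients range over a growing interval.
Van der Waerden \cite{vdW} showed that the Galois group is almost always $S_n$, and Gallagher \cite{Gal} obtained a strong bound for the exceptions from the large sieve.
Van der Waerden's conjecture that the number of exceptions has the same order as the number of reducible polynomials was proved by Bhargava \cite{Bha}.

In the second model, the coefficients lie in a fixed finite set and the degree grows.
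Odlyzko--Poonen \cite{OP} conjectured that almost all $0,1$ polynomials with constant term $1$ are irreducible, and Konyagin \cite{Kon99} showed that a proportion $\gg1/\log n$ of them are.
Bary-Soroker--Kozma \cite{BSK} proved, for coefficients uniform on $\{1,\ldots,210\}$, that the Galois group is $A_n$ or $S_n$ with probability tending to $1$.
Bary-Soroker--Koukoulopoulos--Kozma \cite{BSKK} extended this to many other laws, including the uniform law on any $35$ or more consecutive integers.
Breuillard--Varj\'u \cite{BV} treated general laws under the Riemann hypothesis for Dedekind zeta functions.

These papers leave open the problem of excluding $A_n$.
Bary-Soroker--Goldgraber \cite{BSG} solved it when the coefficients are uniform on an interval whose length tends to infinity with $n$.
For bounded coefficients, Hokken \cite{Hok} counted reciprocal and skew-reciprocal $\pm1$ polynomials with square discriminant.
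The probability that the discriminant vanishes was studied by Peled--Sen--Zeitouni \cite{PSZ} and Feldheim--Sen \cite{FS}.

We treat every coefficient law of finite support.
Throughout, $\mu$ is a finitely supported probability measure on $\ZZ$ which is not a point mass, and
\begin{equation}\label{eq:model}
f(x)=a_nx^n+a_{n-1}x^{n-1}+\cdots+a_1x+a_0.
\end{equation}
Here $a_1,\ldots,a_{n-1}$ are independent with law $\mu$, while $a_0$ and $a_n$ are given nonzero integers of absolute value at most $n$.

\begin{theorem}\label{thm:main}
With probability
\[
1-O_\mu\left(\frac{(\log n)^{16}}{n}\right),
\]
there is a prime $p$ such that $v_p(\Delta(f))=1$ and the inertia group at $p$ in $\Gal(f)$ is generated by a transposition.
In particular,
\[
\PP\bigl(\Delta(f)\text{ is a square}\bigr)\ll_\mu\frac{(\log n)^{16}}{n}.
\]
\end{theorem}

We are not aware of an earlier bound for this probability that saves a power of $n$ for a fixed law $\mu$.
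The theorem is uniform in $a_0$ and $a_n$.
It therefore applies to the usual monic model, in which $a_n=1$ and $a_0$ has law $\mu$ conditioned to be nonzero.
We use that model in the next two corollaries.

\begin{corollary}\label{cor:uncond}
Let $\mu$ be uniform on a set of at least $35$ consecutive integers.
Then $\Gal(f)=S_n$ with probability tending to $1$ as $n\to\infty$.
\end{corollary}

The saving in Theorem~\ref{thm:main} is large enough to give an analogue of van der Waerden's conjecture, in asymptotic form, for $0,1$ polynomials.

\begin{corollary}\label{cor:grh}
Assume the Riemann hypothesis for Dedekind zeta functions.
Then, for every $\mu$,
\[
\PP\bigl(\Gal(f)\ne S_n\bigr)=\PP(f\text{ is reducible})+O_\mu\left(\frac{(\log n)^{16}}{n}\right).
\]
If $\mu$ is uniform on $\{0,1\}$, then
\[
\PP\bigl(\Gal(f)\ne S_n\bigr)=\sqrt{\frac{2}{\pi n}}+O\left(\frac{(\log n)^{16}}{n}\right).
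\]
\end{corollary}

\begin{remark}
The Riemann hypothesis enters only through \cite{BV}; we prove nothing new about irreducibility.
We do not expect the bound in Theorem~\ref{thm:main} to be sharp.
It cannot in general be replaced by $o(n^{-2})$, since for $\pm1$ coefficients and $4\mid n+1$ the discriminant vanishes with probability $\gg n^{-2}$ \cite{PSZ}.
\end{remark}

We find $p$ by looking for a double root of $f$ in $\FF_p$.
Such a root occurs with probability about $1/p$, so the primes up to $Z$ should all fail with probability about $1/\log Z$.
A power saving therefore requires primes as large as $\exp(n^c)$, and we go up to $\exp(n^{1-o(1)})$.
The equidistribution needed in this range is proved in Sections~\ref{sec:equi} and~\ref{sec:sieve}.
It uses a pointwise Fourier estimate of a kind introduced by Konyagin \cite{Kon92}, together with an averaged second moment.
Breuillard--Varj\'u \cite{BV,BV2} use these two ingredients for the values of $f$; our second moment, which also involves $f'$, comes from the size of a discriminant.

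It remains to show that $f$ has no further multiple root in $\overline{\FF}_p$.
For $p<n$, the derivative modulo $p$ does not involve the coefficients $a_j$ with $p\mid j$, and one can decouple $f$ from $f'$ as Poonen does in \cite{Poo}.
This is not available for our primes.
We write $f=A+B$ with $A,B$ independent, and regard a multiple root as a tangency between the graphs of $-A$ and $B$.
Following Ellenberg--Solymosi--Zahl \cite{ESZ}, we lift the graphs to three dimensions and interpolate.
A polynomial $B$ with too many tangencies then satisfies a differential equation.
Such an equation has few solutions, by an argument from Kopparty's work on multiplicity codes \cite{Kop}.

\subsection*{Notation}

Implied constants and the positive constants $c,C$ depend at most on $\mu$, and $n$ is sufficiently large in terms of $\mu$.
We fix $H$ such that $\mu$ is supported in $[-H,H]$, and put
\[
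u=\max_{a}\mu(a)<1,\qquad L=\log n.
\]
We write $\|\theta\|$ for the distance from $\theta$ to $\ZZ$, and $e(\theta)=\exp(2\pi i\theta)$.
The $\ell$th cyclotomic polynomial is $\Phi_\ell$; its degree satisfies $\ell\le2\varphi(\ell)^2$.
A multiple root of $g$ is a common zero of $g$ and $g'$.
The sum of the absolute values of the coefficients of $g$ is $|g|_1$, and the Mahler measure satisfies $M(g)\le|g|_1$.
For an algebraic number $\alpha$ we have $\log M(\alpha)=(\deg\alpha)\hgt(\alpha)$, where $\hgt$ is the logarithmic Weil height.

\section{Values at a fixed point}\label{sec:atoms}

We use the following consequence of Dobrowolski's theorem \cite{Dob}.
If $\alpha$ is a nonzero algebraic number of degree $d$ which is not a root of unity, then
\begin{equation}\label{eq:dob}
\log M(\alpha)\gg(\log 3d)^{-3}.
\end{equation}
Let
\[
U_k=b_0+b_1x+\cdots+b_{k-1}x^{k-1},
\]
where the $b_j$ are independent with law $\mu$.
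The difference $g$ of two possible values of $U_k$ satisfies $|g|_1\le2Hk$.
Put
\[
w(k)=\exp\bigl(-c_0k/(\log k)^4\bigr),
\]
with $c_0>0$ sufficiently small in terms of $\mu$.
The first lemma follows an argument from \cite{Kon99}; see also \cite{BV}.

\begin{lemma}\label{lem:atom0}
Let $k$ be sufficiently large, and let $\alpha\in\CC^\times$ not be a root of unity.
Then $\PP(U_k(\alpha)=z)\le w(k)$ for every $z\in\CC$.
\end{lemma}

\begin{proof}
If $1,\alpha,\ldots,\alpha^{k-1}$ are linearly independent over $\QQ$, the probability is at most $u^k$.
Suppose therefore that $\deg\alpha<k$.

There are at most $\log_2k$ primes $s$ with $\QQ(\alpha^s)\ne\QQ(\alpha)$.
Indeed, if $s$ is such a prime and $s\nmid t$, then $\QQ(\alpha^{st})\ne\QQ(\alpha^t)$, since otherwise $\QQ(\alpha^s)$ would contain $\alpha^t$ and hence $\alpha$.
Raising $\alpha$ to these primes in turn thus divides the degree by at least $2$ each time.

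We can consequently choose a prime $s$ between $C(\log k)^4$ and $2C(\log k)^4$ with $\QQ(\alpha^s)=\QQ(\alpha)$.
If $C$ is large, then \eqref{eq:dob} gives $M(\alpha^s)=M(\alpha)^s>2Hk$.
Hence $\alpha^s$ is not a root of a nonzero $g\in\ZZ[x]$ with $|g|_1\le2Hk$.
Once the $b_j$ with $s\nmid j$ are fixed, the equation $U_k(\alpha)=z$ therefore determines all the others.
Its probability is at most $u^{k/s}\le w(k)$.
\end{proof}

Resultants allow us to transfer this bound to positive characteristic.

\begin{lemma}\label{lem:res}
Let $G,g\in\ZZ[x]$ be nonconstant, with $G$ primitive, and suppose that they have a common zero $\xi\in\overline{\FF}_p$.
If
\[
\#\FF_p(\xi)>M(G)^{\deg g}|g|_1^{\deg G},
\]
then $\Res(G,g)=0$.
\end{lemma}

\begin{proof}
Let $d=[\FF_p(\xi):\FF_p]$, so that $d\le\deg G$.
Modulo $p$, the image of the Sylvester map consists of polynomials vanishing at $\xi$, and so has codimension at least $d$.
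Thus $p^d$ divides the resultant.
Expressing the resultant as a product over the complex roots of $G$ shows that its absolute value is at most $M(G)^{\deg g}|g|_1^{\deg G}$.
\end{proof}

\begin{lemma}\label{lem:atomp}
Let $k$ be sufficiently large, let $p>2H$ be prime, and let $\xi\in\overline{\FF}_p^{\,\times}$.
Suppose that $\#\FF_p(\xi)>(2Hk)^{2k}$, and that $\Phi_\ell(\xi)\ne0$ whenever $\varphi(\ell)<k$.
Then $\PP(U_k(\xi)=z)\le w(k)$ for every $z\in\overline{\FF}_p$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the set of possible values of $U_k$ that take the value $z$ at $\xi$.
We may assume that $\#\mathcal U\ge2$.
The difference of two distinct elements of $\mathcal U$ is nonzero modulo $p$.
It therefore has a primitive irreducible factor $G\in\ZZ[x]$ with $G(\xi)=0$.
We have $\deg G<k$ and $M(G)\le2Hk$.
By the hypotheses on $\xi$, a complex root $\alpha$ of $G$ is neither zero nor a root of unity.

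Lemma~\ref{lem:res} shows that $G$ divides the difference of any two elements of $\mathcal U$.
Thus all elements of $\mathcal U$ take the same value at $\alpha$, and Lemma~\ref{lem:atom0} applies.
\end{proof}

\section{Multiple roots of a sum of independent polynomials}\label{sec:tangency}

We first count the solutions of a differential equation, as in \cite{Kop}.

\begin{lemma}\label{lem:ode}
Let $d,D$ be positive integers and let $p>4dD$ be prime.
Let $Q\in\FF_p[x,y,z]$ be nonzero, with
\begin{equation}\label{eq:degQ}
\deg_xQ<2dD,\qquad \deg_yQ<D,\qquad \deg_zQ<D.
\end{equation}
Then at most $p^4$ polynomials $B\in\FF_p[x]$ of degree at most $d$ satisfy $Q(x,B,B')=0$.
\end{lemma}

\begin{proof}
Fewer than $D$ polynomials $B$ make $Q(x,B,z)$ vanish identically in $x$ and $z$.
Let $B$ be any other solution.
Since $D<p$, there is a least $j$, with $1\le j<D$, such that $(\partial_z^jQ)(x,B,B')\ne0$.
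This polynomial has degree less than $4dD<p$, so it is nonzero at some $t\in\FF_p$.

We claim that $B$ is determined by $(j,t,B(t),B'(t))$.
Suppose that another solution $\widetilde B$ gives the same data.
Then
\[
\widetilde B-B=b(x-t)^i+O\bigl((x-t)^{i+1}\bigr),
\]
with $b\ne0$ and $2\le i\le d$.
Both polynomials satisfy the differential equation given by $\partial_z^{j-1}Q$.
Subtracting these two equations and taking the coefficient of $(x-t)^{i-1}$ gives
\[
ib\,(\partial_z^jQ)\bigl(t,B(t),B'(t)\bigr)=0,
\]
which is impossible because $i<p$.
The number of solutions is therefore at most $D(p^3+1)\le p^4$.
\end{proof}

\begin{proposition}\label{prop:tangency}
Let $d,N$ be positive integers and put $D=\lceil2\sqrt N\rceil$.
Let $A,B$ be independent random polynomials of degree at most $d$ over a field $K$, each taking finitely many values.
Assume one of the following.
\begin{enumerate}
\item[(i)] $K=\FF_p$ with $p>4dD$. In this case put $q=p$.
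\item[(ii)] $K=\QQ$, and the coefficients of $B$ are integers in $[-d,d]$. In this case put $q=8dD$.
\end{enumerate}
Let $\eta=\max_g\PP(B=g)$.
Let $\Xi\subset\overline K$ be a set such that
\[
\PP(A(\xi)=z)\le1/N\quad\text{for all }\xi\in\Xi\text{ and }z\in\overline K.
\]
Then
\[
\PP(A+B\text{ has a multiple root in }\Xi)\le\frac{24d}{\sqrt N}+2\eta q^4.
\]
\end{proposition}

\begin{proof}
Denote the probability by $\delta$.
For each pair of values of $A,B$ whose sum has a multiple root in $\Xi$, choose one such root $\xi(A,B)$.
Let $A_1,\ldots,A_N$ be independent copies of $A$, independent also of $B$.
Let $X$ be the number of distinct points among those $\xi(A_i,B)$ that are defined.

Condition on $B$, and put $\pi_\xi=\PP(\xi(A,B)=\xi\mid B)$.
This event forces $A(\xi)=-B(\xi)$, so $\pi_\xi\le1/N$.
It follows that
\[
\EE(X\mid B)=\sum_\xi\bigl(1-(1-\pi_\xi)^N\bigr)\ge\frac N2\sum_\xi\pi_\xi,
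\]
and hence $\EE X\ge N\delta/2$.

Now condition on $A_1,\ldots,A_N$ instead.
The polynomials $Q\in K[x,y,z]$ satisfying \eqref{eq:degQ} form a space of dimension $2dD^3$.
The identities
\[
Q(x,-A_i,-A_i')=0\qquad(1\le i\le N)
\]
impose at most $4dDN<2dD^3$ linear conditions, so they hold for some $Q\ne0$.
Every multiple root of every $A_i+B$ is a zero of $Q(x,B,B')$, which has degree less than $4dD$.
Thus $X\le4dD$ unless $Q(x,B,B')=0$.

The last equation holds for at most $q^4$ values of $B$.
In case (i), this is Lemma~\ref{lem:ode}.
In case (ii), scale $Q$ to be primitive in $\ZZ[x,y,z]$ and apply the lemma modulo a prime in $(4dD,8dD]$; distinct values of $B$ have distinct reductions.
Since always $X\le N$, we obtain
\[
N\delta/2\le\EE X\le4dD+N\eta q^4.
\]
The proposition follows from $D\le3\sqrt N$.
\end{proof}

Our first application is in characteristic zero.

\begin{corollary}\label{cor:char0}
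Let $m$ be sufficiently large.
The probability that $U_m$ has a multiple root in $\CC^\times$ which is not a root of unity is at most $\exp(-cm/(\log m)^4)$.
This includes the event $U_m=0$.
\end{corollary}

\begin{proof}
Put $k=\lfloor m/2\rfloor$.
Apply Proposition~\ref{prop:tangency}(ii) with
\[
A=U_k,\qquad B=U_m-U_k,\qquad d=m,\qquad N=\lfloor1/w(k)\rfloor.
\]
Lemma~\ref{lem:atom0} supplies the hypothesis on $A$.
We have $\eta\le u^{m/2}$ and $\log q\ll m/(\log m)^4$, so both terms in the resulting bound are acceptable.
\end{proof}

\section{Equidistribution modulo ideals}\label{sec:equi}

A character of a finite ring will mean an additive homomorphism to $\RR/\ZZ$.
The next lemma is a version of Konyagin's estimate \cite{Kon92} for finite quotients of $\ZZ[x]$.

\begin{lemma}\label{lem:kon}
Let $R$ be a quotient of $\ZZ[x]$ of order $V$, where $2\le V\le2^n$, and suppose that $x$ is invertible in $R$.
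Let $\chi$ be a character of $R$.
Assume that $\chi$ is nonzero on $GR$ whenever $G$ is a product of polynomials $\Phi_\ell$ with $\varphi(\ell)\le n$.
Then
\[
\sum_{0\le j<J}\|\chi(x^j)\|^2>\frac14,
\qquad J=\lceil CL^3\log V\rceil,
\]
provided that $C$ is sufficiently large.
\end{lemma}

\begin{proof}
Let $y_j\in[-1/2,1/2]$ be a rational number representing $\chi(x^j)$, and suppose that $\sum_{j<J}y_j^2\le1/4$.
Put $k=\lfloor\log_2V\rfloor+1$.

For $d\ge1$, let $\Lambda_d$ consist of the vectors in $\RR^d$ that reduce to $(\psi(x^j))_{0\le j<d}$ for some character $\psi$ of $R$.
This is a lattice containing $\ZZ^d$ with index dividing $V$.
Every string of $d$ consecutive terms $y_j$ belongs to $\Lambda_d$.
Any $d$ vectors of $\Lambda_d$ have determinant in $V^{-1}\ZZ$.
Moreover, a sublattice of $\Lambda_d$ of any rank has covolume at least $1/V$, because it meets $\ZZ^d$ in a sublattice of index at most $V$.

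The $k$ vectors $(y_i,\ldots,y_{i+J-k})$, for $0\le i<k$, have length at most $1/2$.
Since $2^{-k}<1/V$, they are linearly dependent.
Hence there is a rational linear recurrence sequence $(z_j)$, of order less than $k$, with $z_j=y_j$ for $j\le J-k$.
Let $G\in\QQ[x]$ be its monic minimal polynomial, with degree $d<k$ and roots $\alpha_1,\ldots,\alpha_d$.

Suppose that $d\ge1$, and consider the Hankel matrices
\[
\mathsf H_t=(z_{t+i+j})_{0\le i,j<d}.
\]
Minimality of $G$ makes $\mathsf H_0$ invertible, and $\mathsf H_t\mathsf H_0^{-1}$ is the $t$th power of the companion matrix of $G$.
Thus
\[
\det(X\mathsf H_0-\mathsf H_t)=\det(\mathsf H_0)\prod_{i=1}^d(X-\alpha_i^t).
\]
Take $t=J-3k$ and expand the left side by linearity in the rows.
There are $2^d$ determinants, each lying in $V^{-1}\ZZ$ and having absolute value at most $2^{-d}$.
Multiplication by $V$ therefore gives a nonzero integer polynomial of Mahler measure at most $V$.
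It follows that
\[
t\sum_{i=1}^d\hgt(\alpha_i)\le\log V.
\]
In particular, $\log M(\alpha_i)\le2/(CL^3)$ for each $i$.
As $d\le n$, the bound \eqref{eq:dob} shows that each $\alpha_i$ is zero or a root of unity.

Consequently $G$ is a product of a power of $x$ and of polynomials $\Phi_\ell$ with $\varphi(\ell)\le n$; this also holds when $d=0$.
The recurrence gives $\chi(x^jG)=0$ for $0\le j<k$.
The additive subgroups of $R$ generated by $1,x,\ldots,x^{i}$ increase strictly with $i$ until they reach $R$.
Thus $1,x,\ldots,x^{k-1}$ generate $R$, and $\chi$ vanishes on $GR$.
Since $x$ is invertible, this contradicts the hypothesis.
\end{proof}

For the rest of the paper, put
\[
m=\lfloor n/L^7\rfloor,\qquad \varepsilon=\exp(-c_1L^3),
\]
with $c_1>0$ sufficiently small.
Let $h$ be the difference of two independent copies of $U_m$.
For an ideal $I\subset\ZZ[x]$, define the collision probability
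\[
\kappa(I)=\PP(h\in I).
\]

\begin{proposition}\label{prop:equi}
Let $W=W_0+\sum_{j\in T}a_jx^j$, where $W_0\in\ZZ[x]$ is fixed and $T\subset[1,n-1]$ consists of at least $n/3$ consecutive integers.
Let $I_1,I_2$ be comaximal ideals of $\ZZ[x]$, of finite indices $V_1\ge2$ and $V_2\ge1$.
Assume the following.
\begin{enumerate}
\item The integer $V=V_1V_2$ is at most $\exp(5n/L^6)$, and its prime factors exceed $2H$.
\item The element $x$ is invertible modulo $I_1I_2$.
\item Every $\Phi_\ell$ with $\varphi(\ell)\le n$ is invertible modulo $I_1$.
\end{enumerate}
Then, for every $g\in\ZZ[x]$,
\[
\left|\PP(W-g\in I_1I_2)-\frac{\PP(W-g\in I_2)}{V_1}\right|\le\varepsilon\,\kappa(I_1).
\]
\end{proposition}

\begin{proof}
Write $R=\ZZ[x]/I_1I_2=R_1\times R_2$, where $R_i=\ZZ[x]/I_i$.
By Fourier inversion, the left side is at most
\[
\frac1V\sum_{\chi|_{R_1}\ne0}\ \prod_{j\in T}\bigl|\widehat\mu(\chi(x^j))\bigr|,
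\qquad
\widehat\mu(\theta)=\sum_a\mu(a)e(a\theta).
\]
Let $s$ be the difference of two distinct points in the support of $\mu$.
Then $s$ is invertible in $R$, and $|\widehat\mu(\theta)|\le\exp(-c\|s\theta\|^2)$.

Reserve the first $2m$ elements of $T$ as two blocks of length $m$.
The remainder contains $\gg L^3$ disjoint blocks of length $J$, since $J\ll n/L^3$.
If $\chi$ is nonzero on $R_1$, then so is $y\mapsto\chi(sx^ty)$ for every $t\ge0$.
By (3), Lemma~\ref{lem:kon} applies to all these characters.
The product over the unreserved indices is therefore at most $\varepsilon$.

For either reserved block $T'$, Parseval's identity and (2) give
\[
\frac1V\sum_\chi\prod_{j\in T'}\bigl|\widehat\mu(\chi(x^j))\bigr|^2=\kappa(I_1I_2)\le\kappa(I_1).
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{A sieve for double roots}\label{sec:sieve}

Set
\[
Y=\exp(3L^3),\qquad Z=\exp(n/L^{13}),\qquad K=2\lceil5L\rceil.
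\]
Let $\cN$ be the set of pairs $\nu=(p,r)$, where $p\in(Y,Z]$ is prime and $r\in\FF_p^\times$ is not a zero of any $\Phi_\ell$ with $\varphi(\ell)\le n$.
Define
\[
I_\nu=\bigl(p,(x-r)^2\bigr).
\]
This ideal has index $p^2$, and distinct elements of $\cN$ give comaximal ideals.
We call $\nu\in\cN$ a \emph{node} of a polynomial $g$ if $g\in I_\nu$.
For $\tau\subset\cN$, put $I_\tau=\prod_{\nu\in\tau}I_\nu$.

Only $O(n^3)$ residues $r$ are excluded for each $p$.
Mertens' theorem therefore gives
\begin{equation}\label{eq:lambda}
\lambda:=\sum_{(p,r)\in\cN}\frac1{p^2}
=\log\frac{\log Z}{\log Y}+O(1)
=L-16\log L+O(1).
\end{equation}
Although we have no good bound for an individual $\kappa(I_\tau)$, their sum is under control.

\begin{lemma}\label{lem:average}
For $1\le k\le K$, we have
\[
\sum_{\substack{\tau\subset\cN\\ \#\tau=k}}\kappa(I_\tau)\le2n^{2k}.
\]
\end{lemma}

\begin{proof}
The sum is the expected number of sets of $k$ nodes of $h$.
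The coefficients of $h$ are independent with a common non-degenerate law of finite support, so Corollary~\ref{cor:char0} applies to $h$.
Since $\#\cN\le Z^2$, the event in that corollary contributes at most
\[
Z^{2K}\exp(-cm/L^4)\le\exp\bigl(O(n/L^{12})-cn/L^{11}\bigr)\le1.
\]

Outside this event we can write $h=Gh_1$, where $G$ is a product of a power of $x$ and of cyclotomic polynomials, and $h_1\in\ZZ[x]$ is nonzero and has no multiple complex root.
Let $(p,r)$ be a node of $h$.
Then $G(r)\ne0$, so $r$ is a multiple root of $h_1$ modulo $p$.
The leading coefficient of $h_1$ is prime to $p$.
Hence $\deg h_1\ge2$ and $p\mid\Delta(h_1)$.
Mahler's inequality \cite{Mah} gives
\[
0<|\Delta(h_1)|\le m^mM(h_1)^{2m}\le m^m(2Hm)^{2m}\le n^{3m}.
\]
There are thus at most $m$ possible primes $p>Y$, each with at most $m$ possible residues $r$.
So $h$ has at most $n^2$ nodes, and the lemma follows.
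\end{proof}

\begin{proposition}\label{prop:node}
The probability that $f$ has no node is $O(L^{16}/n)$.
\end{proposition}

\begin{proof}
Let $\sigma_k$ be the $k$th elementary symmetric function of the numbers $p^{-2}$, indexed by $(p,r)\in\cN$.
If $1\le\#\tau\le K$, then $I_\tau$ has index at most $Z^{2K}$.
Proposition~\ref{prop:equi} therefore applies with $I_1=I_\tau$ and $I_2=\ZZ[x]$.
Together with Lemma~\ref{lem:average}, it gives
\[
\sum_{\#\tau=k}\PP(f\in I_\tau)=\sigma_k+O(\varepsilon n^{2k})
\qquad(0\le k\le K).
\]

Since $K$ is even, Bonferroni's inequality bounds the required probability by
\[
\sum_{k=0}^K(-1)^k\sigma_k+O(\varepsilon n^{2K})
\le\prod_{(p,r)\in\cN}(1-p^{-2})+\sigma_{K+1}+O(\varepsilon n^{2K}).
\]
By \eqref{eq:lambda}, the product is at most $e^{-\lambda}\ll L^{16}/n$.
Since $\lambda\le L$, we also have
\[
\sigma_{K+1}\le\frac{\lambda^{K+1}}{(K+1)!}\le(e/10)^{10L}\le\frac1n.
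\]
Finally, $\varepsilon n^{2K}=\exp(-c_1L^3+O(L^2))\le1/n$.
\end{proof}

\section{Excluding a second multiple root}\label{sec:second}

\subsection{Roots of unity}

Let $p\in(Y,Z]$ be prime.
We call $\xi\in\overline{\FF}_p^{\,\times}$ \emph{exceptional} if there is an $\ell$ such that
\[
\Phi_\ell(\xi)=0\quad\text{and}\quad\#\FF_p(\xi)>n^{3\varphi(\ell)}.
\]

\begin{lemma}\label{lem:exceptional}
The probability that $f$ has an exceptional multiple root modulo some prime in $(Y,Z]$ is $O(L^4/n)$.
\end{lemma}

\begin{proof}
We have $|f|_1,|f'|_1\le n^3$ and $M(\Phi_\ell)=1$.
By Lemma~\ref{lem:res}, the event implies that $f(\zeta)=f'(\zeta)=0$ for $\zeta=e(1/\ell)$ and some $\ell$.
In particular, $\varphi(\ell)\le n/2$ and $\ell\le n^2$.

Given the other coefficients, the equation $f(\zeta)=0$ determines $a_1,\ldots,a_{\varphi(\ell)}$.
Its probability is therefore at most $u^{\varphi(\ell)}$.
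For a suitable $C$, the values of $\ell$ with $\varphi(\ell)\ge CL$ contribute $O(1/n)$ in total.

For the remaining $\ell$ we have $\ell\ll L^2$.
Put $t=\lfloor(n-1)/\ell\rfloor$.
Given the $a_j$ with $\ell\nmid j$, the equation $f'(\zeta)=0$ determines $\sum_{1\le i\le t}ia_{i\ell}$.
By Fourier inversion and the bound for $\widehat\mu$ used above, this sum takes a given value with probability at most
\[
\int_0^1\exp\Bigl(-c\sum_{i=1}^t\|i\theta\|^2\Bigr)\,d\theta.
\]
If $\|\theta\|\ge1/t$, then $\sum_{i\le t}(1-\cos2\pi i\theta)\ge t/2$, and the integrand is at most $\exp(-ct)$ after adjusting $c$.
The integral is thus $O(1/t)=O(\ell/n)$.
Summing over $\ell\ll L^2$ proves the lemma.
\end{proof}

\subsection{The remaining points}

Write $f=A+B$, where
\[
A=\sum_{1\le j\le n/2}a_jx^j.
\]
The next lemma shows that the value of $A$ at a second point remains spread out when its class modulo $I_\nu$ is prescribed.

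\begin{lemma}\label{lem:joint}
Let $\nu=(p,r)\in\cN$, and let $\xi\in\overline{\FF}_p^{\,\times}$ be non-exceptional and different from $r$.
For all $g\in\ZZ[x]$ and $z\in\overline{\FF}_p$, we have
\[
\PP\bigl(A-g\in I_\nu,\ A(\xi)=z\bigr)\le n^{-5}p^{-2}+\varepsilon\kappa(I_\nu).
\]
\end{lemma}

\begin{proof}
Let $k$ be either $\lfloor L^2\rfloor$ or $m$.
If $\#\FF_p(\xi)>n^{3k}$, then $\xi$ satisfies the hypotheses of Lemma~\ref{lem:atomp}, because it is not exceptional.
Fixing all but $k$ consecutive coefficients of $A$, we obtain
\begin{equation}\label{eq:atomA}
\#\FF_p(\xi)>n^{3k}\quad\Longrightarrow\quad\PP(A(\xi)=z)\le w(k).
\end{equation}
This proves the lemma when $\#\FF_p(\xi)>n^{3m}$, since $w(m)\le n^{-5}Z^{-2}$.

Suppose that $\#\FF_p(\xi)\le n^{3m}$.
We may assume that $z\in\FF_p(\xi)$.
Let $I_2$ be the kernel of evaluation at $\xi$.
It is comaximal with $I_\nu$, and the product of the two indices is at most $Z^2n^{3m}\le\exp(5n/L^6)$.
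By the Chinese remainder theorem and Proposition~\ref{prop:equi}, the required probability is at most
\[
p^{-2}\,\PP(A(\xi)=z)+\varepsilon\kappa(I_\nu).
\]
Since $p>Y$, we may use \eqref{eq:atomA} with $k=\lfloor L^2\rfloor$.
For this choice, $w(k)\le n^{-5}$.
\end{proof}

\begin{proposition}\label{prop:second}
The probability that $f$ has a node $(p,r)$ together with a non-exceptional multiple root $\xi\in\overline{\FF}_p^{\,\times}\setminus\{r\}$ is $O(L/n)$.
\end{proposition}

\begin{proof}
Call $\nu=(p,r)$ good if $\varepsilon\kappa(I_\nu)\le n^{-5}p^{-2}$.
Proposition~\ref{prop:equi} and Lemma~\ref{lem:average} give
\[
\sum_{\nu\text{ not good}}\PP(f\in I_\nu)
\le(n^5+1)\varepsilon\sum_{\nu\in\cN}\kappa(I_\nu)
\ll\varepsilon n^7\ll\frac1n.
\]

Let $\nu$ be good.
By Proposition~\ref{prop:equi}, each of $A$, $B$ and $f$ lies in any given class modulo $I_\nu$ with probability between $p^{-2}/2$ and $2p^{-2}$.
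The event $f\in I_\nu$ is the disjoint union, over classes $g$ modulo $I_\nu$, of the events
\[
A-g\in I_\nu,\qquad B+g\in I_\nu.
\]
Condition on one of these events, and reduce modulo $p$.
The polynomials $A$ and $B$ remain independent.
For every non-exceptional $\xi\ne0,r$, Lemma~\ref{lem:joint} shows that $A(\xi)$ takes each value with conditional probability at most $4n^{-5}\le n^{-4}$.
The polynomial $B$ takes each value with conditional probability at most $2p^2u^{n/3}$.

Apply Proposition~\ref{prop:tangency}(i) with $d=n$ and $N=n^4$, as we may since $p>Y>8n^3$.
The conditional probability of a multiple root at such a point $\xi$ is at most
\[
\frac{24}{n}+4Z^6u^{n/3}\ll\frac1n.
\]
Summing over $g$ and over the good $\nu$, we obtain a contribution $O(\lambda/n)=O(L/n)$.
\end{proof}

\section{Discriminants and Galois groups}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
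For $\nu=(p,r)\in\cN$, the ideals
\[
\bigl(p,(x-r)^3\bigr)\quad\text{and}\quad(p,x-r)^2
\]
have index $p^3$ and are contained in $I_\nu$.
By Proposition~\ref{prop:equi}, the polynomial $f$ lies in either given one with probability at most $p^{-3}+\varepsilon\kappa(I_\nu)$.
Lemma~\ref{lem:average} shows that the sum of these probabilities over $\cN$ is $O(Y^{-1}+\varepsilon n^2)=O(1/n)$.

Combine this with Propositions~\ref{prop:node} and~\ref{prop:second} and Lemma~\ref{lem:exceptional}.
No prime above $Y$ divides $a_0a_n$, so reduction modulo such a prime preserves the degree and does not make $0$ a root.
Thus, with probability $1-O(L^{16}/n)$, there are a prime $p>Y$ and an integer $r$ such that
\[
f\equiv(x-r)^2\,\overline g\pmod p,
\qquad f\notin(p,x-r)^2,
\]
where $\overline g\in\FF_p[x]$ is separable of degree $n-2$ and $\overline g(r)\ne0$.
Given the first condition, the second says that $p^2\nmid f(r)$.

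Hensel's lemma gives $f=g_1g_2$ in $\ZZ_p[x]$, where $g_2$ reduces to $\overline g$ and
\[
g_1=(x-r)^2+b_1(x-r)+b_0,\qquad p\mid b_0,b_1.
\]
Since $g_2(r)$ is a unit, we have $v_p(b_0)=1$.
As $p$ is odd, $\Delta(g_1)=b_1^2-4b_0$ has valuation $1$.
The other two factors in
\[
\Delta(f)=\Delta(g_1)\Delta(g_2)\Res(g_1,g_2)^2
\]
are units, so $v_p(\Delta(f))=1$.
The roots of $g_2$ generate an unramified extension of $\QQ_p$, while $g_1(x+r)$ is Eisenstein.
Inertia therefore exchanges the roots of $g_1$ and fixes all the others.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uncond}]
For these laws, Bary-Soroker--Koukoulopoulos--Kozma \cite{BSKK} prove that $f$ is irreducible with Galois group $A_n$ or $S_n$ with probability tending to $1$.
Condition on $a_0$ and apply Theorem~\ref{thm:main} to exclude $A_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grh}]
Under the stated hypothesis, Breuillard--Varj\'u \cite[Theorem~2]{BV} prove the following.
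With probability $1-O(\exp(-c\sqrt n/\log n))$, the polynomial $f$ is a product of cyclotomic polynomials and one irreducible polynomial whose Galois group contains the alternating group on its roots.
Hence the probability that $f$ is irreducible with Galois group other than $A_n$ and $S_n$ is $O(1/n)$.
Theorem~\ref{thm:main} bounds the probability of $A_n$, which proves the first formula.

For $0,1$ polynomials with $a_0=a_n=1$, they also show \cite[Corollary~3]{BV} that the probability of reducibility is $\sqrt{2/(\pi n)}+O(1/n)$.
This gives the second formula.
\end{proof}

\end{document}
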